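\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\epsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}

\title{The Krein matrix and the high-frequency isolas\\ of Stokes waves in deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At zero amplitude the linearization about a deep-water Stokes wave has a double eigenvalue at $i(p^2-1)/4$ for each integer $p\ge2$. Berti, Corsi, Maspero and Ventura conjectured that at amplitude $\eps$ each of these produces a closed curve of unstable spectrum, an isola, of size $\eps^{p+2}$. The case $p=2$ was known. We prove the conjecture for all $p\ge3$, with maximal growth rate $\sqrt{p^2-1}\,\eps^{p+2}/(4\,p!)$ to leading order. The proof uses a $2\times2$ Krein matrix built on a Hill operator. The construction is uniform in $p$, so it describes all of the high-frequency unstable spectrum of a fixed small wave. We find that for large $p$ the $p$-th isola disappears at an amplitude asymptotic to $2^{-p/2}$, and then reopens. Nevertheless, for all but countably many small amplitudes every isola is present.
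\end{abstract}

\section{Introduction}

This paper concerns the spectral stability of small Stokes waves on water of infinite depth, under two-dimensional perturbations. We use two tools. The first is the Krein matrix of Kapitula, Parker and Sandstede \cite{KPS}. It compresses a star-even spectral problem to a finite Hermitian matrix, and the slopes of the eigenvalues of this matrix record the Krein signatures. In \cite[Section~4]{KPS} it was used to locate the collisions which may produce instability bubbles for KdV-like equations. The second tool is a change of variables which turns the water wave problem into Hill's equation, up to a nonlocal term that acts only on negative wavenumbers.

We first recall the problem. Let the wave have period $2\pi$, unit speed, and amplitude $\eps$. When $\eps=0$ a perturbation with wavenumber $k$ has the eigenvalues $\lambda=i(k\mp\sqrt{|k|})$. Two wavenumbers interact only if they differ by an integer. In the upper half-plane the resulting collisions are
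\[
\lambda=i\,\frac{p^2-1}{4},\qquad k=\frac{(p\pm1)^2}{4},\qquad p=2,3,\dots
\]
The colliding eigenvalues have opposite Krein signature, so instability is possible \cite{MS,McLean}. Deconinck and Oliveras \cite{DO} computed small closed curves of unstable spectrum at such collisions, and conjectured that there is an infinite sequence of them. These curves are now called isolas. Formal expansions for $p=2,3$ are given in \cite{CDT}. The Benjamin--Feir spectrum near the origin is a separate matter, and is described in \cite{NS,BMV1}.

In finite depth the isola with $p=2$ was established by Hur and Yang \cite{HY}. Berti, Corsi, Maspero and Ventura \cite{BCMV} then proved that for each $p$, and outside a set of isolated depths, the $p$-th isola exists for $\eps$ below a $p$-dependent threshold and has size $\eps^p$. They also showed that infinite depth is degenerate for \emph{every} $p$: the coefficient of $\eps^p$ vanishes. They conjectured \cite[Section~1.1]{BCMV} that at a degenerate depth the isola still exists, with size $\eps^{p+2}$.

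In deep water this was proved for $p=2$ by Berti, Maspero and Ventura \cite{BMV4}, through a fourth-order expansion. More recent work treats three-dimensional perturbations \cite{BMR} and the first isola with constant vorticity \cite{HHY}. We know of no published proof that a deep-water isola with $p\ge3$ exists.

Our goal is to settle the deep-water conjecture, and to determine what happens when the amplitude is fixed and $p$ is not. We prove that there is an $\eps_0>0$, independent of $p$, such that the following hold for $0<\eps<\eps_0$.
\begin{enumerate}
\item[(a)] In $\im\lambda\ge7/4$ the unstable spectrum consists of at most one nearly elliptical isola for each $p\ge3$, and nothing else (Theorem~\ref{t:structure}).
\item[(b)] For each $p\ge3$ the isola is present when $\eps$ is small enough, and its maximal growth rate is (Theorem~\ref{t:size})
\[
\frac{\sqrt{p^2-1}}{4\,p!}\,\eps^{p+2}+O(\eps^{p+4}).
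\]
\item[(c)] For large $p$ the isola first disappears at $\eps=2^{-p/2}(1+O(p^{-1/2}))$ (Theorem~\ref{t:close}). Thus the threshold in (b) cannot be uniform in $p$.
\item[(d)] For all but countably many $\eps$, all the isolas are present at once (Theorem~\ref{t:all}).
\end{enumerate}
We do not treat the degenerate finite depths, where the conjecture of \cite{BCMV} remains open.

The reason for (b) is as follows. The coefficient in Hill's equation is the effective gravity felt by a surface particle, divided by the speed of that particle. As a function of the particle's travel time this ratio is nearly constant. Its $p$-th Fourier coefficient is $\eps^{p+2}/p!$ to leading order, and so the first Born term already gives the size of the isola.

Several ingredients have antecedents. Effective gravity is central to the study of short waves riding on long ones \cite{LH}, and to Wu's formulation of the water wave problem \cite{Wu}. The weighted Neumann series in Section~\ref{s:hill} comes from the theory of spectral gaps for Hill's equation \cite{KM,Poschel}. The passage from a $2\times2$ matrix to an ellipse follows \cite{BMV4,BCMV}. The use of Bernoulli's law to continue a Stokes wave into the complex plane appears in \cite{CT,Lushnikov}.

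The outline is as follows. Section~\ref{s:2} derives the Hill operator. Section~\ref{s:3} constructs the Krein matrix, and Section~\ref{s:4} uses it to prove (a). Section~\ref{s:5} proves (b). Section~\ref{s:6} proves (c) and (d), and ends with the deferred expansion of the Hill potential.

Throughout, $\delta=\eps^2$ and $D=-i\partial$. Inner products are averages over a period, and are conjugate-linear in the first slot. The constants $c,C>0$, the symbol $O(\cdot)$, and the symbol $o(1)$ as $\eps\to0$ are uniform in $p$, except in Section~\ref{s:5} and in (b) above.

\section{The spectral problem}\label{s:2}

\subsection{Stokes waves and their linearization}

Since the speed is one, the gravity $g$ depends on the amplitude. In the moving frame the fluid is the image of the lower half-plane under a conformal map $Z(u)$, and the complex potential is $-u$. For real $u$ set $b=|Z'|^{-2}$. Bernoulli's law states that $b+2g\im Z$ is constant.

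The small Stokes waves are given by the classical convergent expansion \cite{LC,BMV2}. The term of order $\eps^j$ contains only harmonics of order at most $j$ and of the same parity as $j$ (see also \cite[Section~2]{BCMV}). Equivalently,
\begin{equation}\label{e:stokes}
\overline{Z'(u)}=P(\eps e^{iu},\delta),\qquad P(\omega,\delta)=1+\omega+O(\omega^2),\qquad g=1-\delta+O(\delta^2),
\end{equation}
where $P$ and $g$ are holomorphic near the origin and have real Taylor coefficients. The normalization of $P$ defines $\eps$. Using the first Fourier coefficient of the physical profile instead, or units with $g=1$, changes $\eps$ or $\lambda$ by a factor $1+O(\delta)$.

In terms of the good unknown, the linearized equations are \cite{NS,BMV1}
\[
\eta_t=\partial_x(U\eta)+G\psi,\qquad \psi_t=U\psi_x-\mathfrak a\eta .
\]
Here $-U$ is the horizontal velocity on the surface, $G$ is the Dirichlet--Neumann operator, and $-\mathfrak a$ is the vertical derivative of the pressure. Put $x=\re Z(u)$ and multiply $\eta$ by $x_u$. The spectral problem becomes
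\begin{equation}\label{e:evp}
\lambda\eta=(b\eta)'+|D|\psi,\qquad \lambda\psi=b\psi'-a\eta,\qquad a=\mathfrak a/x_u .
\end{equation}
This is the problem studied in \cite{BMV4}. Its spectrum on the line is the union, over $\mu\in\mathbb R$, of the eigenvalues for which $e^{-i\mu u}(\eta,\psi)$ is $2\pi$-periodic. The \emph{unstable spectrum} is the set of such eigenvalues with $\re\lambda\ne0$.

Let $\tau=\int_0^u du/b$ be the travel time of a surface particle, and set $\Omega=a/b$. The pressure gradient is normal to the surface, so Euler's equation there reads $Z_{\tau\tau}+ig=iaZ'=i\Omega Z_\tau$. Also $Z_\tau=bZ'=1/P$. With $\omega=\eps e^{iu}$, this equation and the derivative of Bernoulli's law give
\begin{equation}\label{e:basic}
\Omega=gP-b\,\frac{\omega P_\omega}{P},\qquad i\omega_\tau=-b\omega,\qquad ib_\tau=g\Big(bP-\frac1P\Big).
\end{equation}
The functions $b,\Omega$ are real and even, and both equal one when $\eps=0$.

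\begin{lemma}\label{l:apriori}
Every eigenvalue of \eqref{e:evp} satisfies $|\re\lambda|\le C\eps$.
\end{lemma}

\begin{proof}
Pair the first equation with $a\eta$ and the second with $|D|\psi$, add, and take real parts:
\[
\re\lambda\,\big(\langle\eta,a\eta\rangle+\langle\psi,|D|\psi\rangle\big)=\tfrac12\langle\eta,(ab'-a'b)\eta\rangle+\re\langle|D|\psi,b\psi'\rangle .
\]
The last term equals $\frac i2\sum(|k|l-|l|k)\hat b_{k-l}\overline{\hat\psi_k}\hat\psi_l$, summed over $k,l\in\mu+\mathbb Z$. Only pairs with $kl<0$ contribute, and for these $2|kl|\le|k-l|\,|kl|^{1/2}$. Since $a-1$ and $b-1$ are $O(\eps)$ with all derivatives, the right side is at most $C\eps$ times the bracket on the left. If the bracket vanishes, then $\eta=0$, $\psi$ is constant, and $\lambda=0$.
\end{proof}

\subsection{Reduction to a Hill operator}

Write $\lambda=i\sigma$ and eliminate $\eta$. We obtain the quadratic star-even problem
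\[
(Db-\sigma)a^{-1}(bD-\sigma)\psi-|D|\psi=0 .
\]
Split $|k|=k+r(k)$, where $r(k)=2\max\{-k,0\}$. After multiplication by $b$, and with $D_\tau=bD$,
\begin{equation}\label{e:pencil}
(D_\tau-\sigma)\Omega^{-1}(D_\tau-\sigma)\psi-D_\tau\psi-b\,r(D)\psi=0 .
\end{equation}
Set
\[
\Xi=\frac12\int_0^\tau\Omega\,d\tau,\qquad s=\kappa\int_0^\tau\sqrt\Omega\,d\tau .
\]
The constants $\nu,\theta,\kappa$ are defined by requiring that
\begin{equation}\label{e:periodic}
\tau-u/\nu,\qquad \Xi-\theta u,\qquad s-u
\end{equation}
be periodic in $u$. They are holomorphic in $\delta$, and $\nu,2\theta,\kappa=1+O(\delta)$.

By \eqref{e:stokes}, the functions $b$, $\Omega$ and the odd functions \eqref{e:periodic} are holomorphic functions of the pair $(\eps e^{-iu},\eps e^{iu})$ near the origin. The functions \eqref{e:periodic} vanish there. Hence
\[
(z,z^*)=(\eps e^{-is},\eps e^{is})
\]
is another pair of holomorphic coordinates, and $zz^*=\delta$. We fix $\rho_0\in(0,1)$ so small that all these functions are holomorphic and bounded on the closed polydisc of radius $\rho_0$ in either pair, with $b$ and $\Omega$ close to one.

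The substitution $\psi=e^{i(\sigma\tau+\Xi)}y$ turns the local part of \eqref{e:pencil} into $-(\Omega^{-1}y_\tau)_\tau-\frac14\Omega y-\sigma y$. The Liouville substitution $y=\Omega^{1/4}Y(s)$ turns this into $\Omega^{1/4}(\kappa^2D_s^2+Q-\sigma)Y$, where
\begin{equation}\label{e:Q}
Q=-\tfrac14\Omega+\kappa^2\,\Omega^{1/4}\partial_s^2\,\Omega^{-1/4}.
\end{equation}
The potential is real and even, and has the form
\[
Q(s)=\sum_{j\in\mathbb Z}\eps^{|j|}Q_{|j|}(\delta)e^{ijs},\qquad Q_j(\delta)=\sum_{n\ge0}Q_j^{(n)}\delta^n .
\]
The next lemma contains all that we need to know about it. The proof is in Section~\ref{s:proof}.

\begin{lemma}\label{l:Q}
We have $Q_0^{(0)}=-1/4$, and for $j\ge1$,
\[
Q_j^{(0)}=0,\qquad Q_j^{(1)}=\frac{j^2-1}{4\,j!},\qquad Q_j^{(2)}=-\frac{17}{64}\,\frac{j^22^j}{j!}\big(1+O(j^{-1/2})\big).
\]
If $\rho\ge1$, $j\ge0$, $N\in\{1,2,3\}$, and $\delta\in\mathbb C$ satisfies $|\delta|\le ce^{-\rho}$, then
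\begin{equation}\label{e:Qbound}
\Big|Q_j(\delta)-\sum_{n<N}Q_j^{(n)}\delta^n\Big|\le C\rho^2(\rho+1)^{-j}\big(|\delta|e^\rho\big)^N .
\end{equation}
\end{lemma}

Let $q=Q-Q_0$. In the Banach algebra with norm $\|f\|_\rho=\sum_j|\hat f_j|(\rho/|\eps|)^{|j|}$, the lemma gives
\begin{equation}\label{e:qnorm}
\|q\|_\rho\le C\rho^3|\delta|e^\rho .
\end{equation}

\section{The Krein matrix}\label{s:3}

\subsection{General construction}

Fix $p\ge3$. Along with $(\sigma,\mu)$ we use the coordinates
\[
\xi=\mu-\frac\sigma\nu-\theta-\frac p2,\qquad \zeta=\sigma-Q_0-\frac{\kappa^2p^2}{4}.
\]
The phase
\[
\phi=\sigma(\tau-u/\nu)+(\Xi-\theta u)+(\xi+p/2)(s-u)
\]
is periodic. For a $2\pi$-periodic function $f(s)$ put $\cM f=\Omega^{1/4}e^{i\phi}f(s(u))$. With $\psi=e^{i\mu u}\cM f$, equation \eqref{e:pencil} becomes $\cA f=0$, where
\[
\cA=\cA_0+q-\cR,\qquad \cR=\cM^{-1}b\,r(D+\mu)\cM,
\]
and $\cA_0$ multiplies $e^{ijs}$ by
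\[
d_j=\kappa^2(j+\xi)(j+p+\xi)-\zeta .
\]
Since $ds=\kappa\sqrt\Omega\,du/b$,
\begin{equation}\label{e:Rform}
\langle f_1,\cR f_2\rangle=\kappa\langle\cM^\sharp f_1,r(D+\mu)\cM f_2\rangle .
\end{equation}
Here and below $\sharp$ means that $(\sigma,\mu)$ is replaced by its complex conjugate.

Let $S$ be a finite-dimensional subspace, and let $\Pi$ be the orthogonal projection onto $S^\perp$. Suppose that $\Pi\cA\Pi$ has an inverse $\cG$ on $S^\perp$. Following \cite[Section~2.1]{KPS}, the Krein matrix is
\[
K=\big(\cA-\cA\Pi\cG\Pi\cA\big)\big|_S ,
\]
and $\cA$ has a kernel if and only if $\det K=0$.

We will need this matrix on the following sets. For real $\sigma\ge7/4$ define $x>0$ by $\kappa^2x^2=\sigma-Q_0$. Then $x\ge1.41$ for small $\eps$. Let
\[
\cW_p=\big\{(\sigma,\mu)\in\mathbb R^2:\ \sigma\ge7/4,\ |x-p/2|\le1/4,\ |\xi|\le1/2\big\}.
\]
Every real pair with $\sigma\ge7/4$ lies in some $\cW_p$, $p\ge3$, once $\mu$ is shifted by an integer.

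The multiplier $r(D+\mu)$ is only piecewise analytic in $\mu$. If $n\le\mu\le n+1$ with $n\in\mathbb Z$, it multiplies $e^{ilu}$ by $-2(\mu+l)$ for $l\le-n-1$, and by zero otherwise. We use this formula for complex $\mu$ as well, and call the result the \emph{$n$-th branch}. We consider it on the complex $c_0$-neighborhood $\cW_{p,n}$ of $\cW_p\cap\{n\le\mu\le n+1\}$. The small constant $c_0$ is fixed in Lemma~\ref{l:inverse}.

\subsection{Subspace selection}

We choose the two resonant modes of the Hill operator,
\[
S=\operatorname{span}\{e_+,e_-\},\qquad e_+=1,\quad e_-=e^{-ips}.
\]
The operator $\cR$ is not small, so the existence of $\cG$ needs proof. Set $\cV=\kappa^{1/2}|r(D+\mu)|^{1/2}\cM$. By \eqref{e:Rform}, $\cR=(\cV^\sharp)^*\mathcal U\cV$ with $\|\mathcal U\|\le1$.

\begin{lemma}\label{l:inverse}
If $c_0$ and $\eps$ are small, then on $\cW_{p,n}$ we have $|d_j|\ge p/12$ for $j\ne0,-p$, the inverse $\cG$ exists, and $\|\cV\cG(\cV^\sharp)^*\|\le C$.
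\end{lemma}

\begin{proof}
First let $(\sigma,\mu)\in\cW_p$ and $\psi=e^{i\mu u}\cM f$. Suppose that $\Psi(u,v)$, $0\le v\le h$, has Floquet exponent $\mu$ in $u$, equals $\psi$ at $v=0$, and vanishes at $v=h$. For $k<0$ its Fourier coefficients satisfy $\hat\psi_k=-\int_0^he^{kv}(\partial_v+k)\hat\Psi_k\,dv$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{e:dbar}
\langle\psi,r(D)\psi\rangle\le\int_0^h\|(\partial_u+i\partial_v)\Psi\|^2\,dv .
\end{equation}
Write $\psi=e^{i\Theta}y$ with $\Theta=\sigma\tau+\Xi$, and take
\[
h=\tfrac12\log(1/\eps),\qquad \Psi=e^{i\Theta(u+iv)}\,y(u)\,(1-v/h).
\]
In this strip $\Theta'=(\sigma+\Omega/2)/b=(\sigma+\frac12)(1+O(\sqrt\eps))$. Hence $|e^{i\Theta}|^2\le e^{-(2\sigma+1)(1-o(1))v}$. The operator $\partial_u+i\partial_v$ annihilates $e^{i\Theta}$, so \eqref{e:dbar} yields
\[
\langle\psi,r(D)\psi\rangle\le\frac{1+o(1)}{2\sigma+1}\big(\|y'\|+\|y\|/h\big)^2 .
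\]

Now take a point of $\cW_{p,n}$. Let $\sigma_1,\xi_1,x$ belong to a point of $\cW_p\cap\{n\le\mu\le n+1\}$ within distance $c_0$ of it. Passing from the real point to the complex one increases $|r|$ by at most $2c_0$. It also multiplies $\cM$ by a function which is $1+O(\eps)$ in $C^1$. With $t_j=|j+p/2+\xi_1|$ we obtain
\[
\|\cV f\|^2\le\frac{1+o(1)}{2\sigma_1+1}\sum_jt_j^2|\hat f_j|^2+(Cc_0+o(1))\|f\|^2 .
\]
For $j\ne0,-p$ we have $|t_j-p/2|\ge1/2$, and so $|t_j-x|\ge1/4$. It follows that
\[
|d_j|\ge(1-Cc_0)\kappa^2|t_j^2-x^2|\ge p/12,\qquad t_j^2\le(2x+1)|t_j^2-x^2| .
\]
Moreover $2\sigma_1+1=(2x^2+\frac12)(1+O(\delta))$, and $(2x+1)/(2x^2+\frac12)<0.86$ for $x\ge1.41$. Thus, if $c_0$ and $\eps$ are small,
\[
\|\cV f\|^2\le0.9\,\langle f,|\cA_0|f\rangle,\qquad f\in S^\perp .
\]
The same bound holds for $\cV^\sharp$. Since $\|q\|_\infty=O(\delta)$, the operator $|\cA_0|^{-1/2}\Pi\cA\Pi|\cA_0|^{-1/2}$ on $S^\perp$ is within $0.95$ of a unitary operator. Its inverse has norm at most $20$, which proves the lemma.
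\end{proof}

Each branch of $K$ is holomorphic in $(\sigma,\mu)$ and real analytic in $\eps$. To see this, note that the columns of $K$ are determined by the bordered system
\[
\cA f=K_{+j}e_++K_{-j}e_-,\qquad \langle e_i,f\rangle=\delta_{ij},\qquad i,j\in\{+,-\}.
\]
Written for the unknown $\cM f$ in the variable $u$, this is an invertible linear map $H^2\times\mathbb C^2\to L^2\times\mathbb C^2$ which depends analytically on all the parameters.

For real $(\sigma,\mu)$ the operator $\cA$ is self-adjoint, and it commutes with the map $f(s)\mapsto\overline{f(-s)}$, which fixes $e_\pm$. So $K$ is real and symmetric there. By analytic continuation $K_{+-}=K_{-+}$ everywhere.

\subsection{Comparison with Hill's equation}\label{s:hill}

Let $K^0$ be the Krein matrix of $\cA_0+q$ for the same subspace. Put
\[
\Phi_\pm=\sum_{m\ge0}\big(-\cA_0^{-1}\Pi q\big)^me_\pm .
\]
Then $\Pi(\cA_0+q)\Phi_\pm=0$ and $K^0_{ij}=\langle e_i,\cA_0e_j\rangle+\langle e_i,q\Phi_j\rangle$. After division by $e_\pm$, the $m$-th term of the series has $\|\cdot\|_\rho$-norm at most $(12\|q\|_\rho/p)^m$. Consequently, if $\|q\|_\rho\le1/8$, then $\|\Phi_\pm/e_\pm\|_\rho\le2$ and
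\begin{equation}\label{e:born}
K^0_{+-}=\hat q_p-\sum_{j\ne0,p}\frac{\hat q_j\hat q_{p-j}}{d_{-j}}+O\big(\|q\|_\rho^3(\eps/\rho)^p\big).
\end{equation}
The sum is $O(\|q\|_\rho^2(\eps/\rho)^p)$. By \eqref{e:qnorm} the choice $\rho=1$ is always allowed, and it also gives
\begin{equation}\label{e:diag}
K^0_{\pm\pm}=\kappa^2\xi(\xi\pm p)-\zeta+O(\delta^2/p).
\end{equation}

\begin{lemma}\label{l:compare}
On $\cW_{p,n}$ the integer $J=n+1-p$ satisfies $J\ge p^2/50$, and
\[
|K_{\pm\pm}-K^0_{\pm\pm}|\le(C\eps)^{2J},\qquad
|K_{+-}-K^0_{+-}|\le(C\eps)^{2J+p}\big(|n+1-\mu|+\delta\big).
\]
\end{lemma}

\begin{proof}
On $\cW_p$ we have $\mu-p\ge(1-C\delta)(\sigma+\frac12)-\frac{p+1}2$. For $p=3$ this is at least $\frac14-o(1)$. For $p\ge4$ it is at least $(4p^2-12p-3)/16-C\delta p^2$. The bound on $J$ follows.

The Krein matrix is unchanged if elements of $S^\perp$ are added to the basis vectors on either side. Using $\Phi^\sharp_i$ on the left and $\Phi_j$ on the right, we get
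\[
K_{ij}=K^0_{ij}-\langle\Phi_i^\sharp,\cR\Phi_j\rangle-\langle\Phi_i^\sharp,\cR\Pi\cG\Pi\cR\Phi_j\rangle .
\]
By Lemma~\ref{l:inverse},
\begin{equation}\label{e:product}
|K_{ij}-K^0_{ij}|\le C\,\|\cV^\sharp\Phi_i^\sharp\|\,\|\cV\Phi_j\| .
\end{equation}

The functions $\Phi_\pm/e_\pm$ are bounded by $2$ for $|\im s|\le\log(1/\eps)$. After decreasing $\rho_0$ if necessary, this strip contains the image of the strip $|\im u|\le\log(\rho_0/\eps)$, on which $|\phi|\le Cp^2$. So $\cM\Phi_+$ and $e^{ipu}\cM\Phi_-$ are holomorphic there and bounded by $e^{Cp^2}$. Shifting the contour gives
\[
|\widehat{\cM\Phi_+}(l)|\le e^{Cp^2}(\eps/\rho_0)^{|l|},\qquad
|\widehat{\cM\Phi_-}(l)|\le e^{Cp^2}(\eps/\rho_0)^{|l+p|}.
\]
The multiplier $r$ is supported on $l=-n-1-m$, $m\ge0$, where $|r|\le2(|n+1-\mu|+m)$. Sum over $m$, and use $J\ge p^2/50$ to absorb $e^{Cp^2}$:
\[
\|\cV\Phi_-\|^2\le(C\eps)^{2J}\big(|n+1-\mu|+\delta\big),\qquad
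\|\cV\Phi_+\|^2\le(C\eps)^{2J+2p}\big(|n+1-\mu|+\delta\big).
\]
The same bounds hold with $\sharp$, and \eqref{e:product} finishes the proof.
\end{proof}

Since $J\ge\max\{1,p^2/50\}$, we have $(C\eps)^{2J}=O(\delta/p)$. Combining the estimates above,
\begin{equation}\label{e:K}
K=\begin{pmatrix}\kappa^2\xi(\xi+p)-\zeta&0\\0&\kappa^2\xi(\xi-p)-\zeta\end{pmatrix}+E,\qquad E=O(\delta/p).
\end{equation}
By Cauchy's estimates the first derivatives of $E$ are also $O(\delta/p)$ on the $c_0/2$-neighborhoods. Adjacent branches agree at integer $\mu$. Hence, for real $\mu$, the true matrix $E$ is holomorphic in $\sigma$ and Lipschitz in $(\sigma,\mu)$ with constant $O(\delta/p)$.

\section{The Krein eigenvalues}\label{s:4}

When $\eps=0$ the Krein eigenvalues are the diagonal entries $K_{\pm\pm}$. At fixed $\mu$ their $\sigma$-derivatives have opposite signs, which reflects the opposite Krein signatures \cite[Section~3]{KPS}. For $\eps>0$ we look for the real point at which both entries vanish. By \eqref{e:K} it solves
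\begin{equation}\label{e:cross}
\xi=\frac{E_{--}-E_{++}}{2p\kappa^2},\qquad \zeta=\kappa^2\xi^2+\frac{E_{++}+E_{--}}2 .
\end{equation}
The right side is a contraction on a square $|\xi|,|\zeta|\le C\delta/p$. Its fixed point, written in the original coordinates as $(\sigma_p,\mu_p)$, is continuous in $\eps$. Define the real number
\[
\beta_p(\eps)=K_{+-}(\sigma_p,\mu_p).
\]
This number determines the unstable spectrum.

\begin{theorem}\label{t:structure}
There is an $\eps_0>0$ such that for $0<\eps<\eps_0$ the unstable spectrum in $\im\lambda\ge7/4$ equals $\bigcup_{p\ge3}\Gamma_p\setminus i\mathbb R$, where the sets $\Gamma_p$ are as follows.
\begin{enumerate}
\item[(a)] If $\beta_p(\eps)=0$, then $\Gamma_p$ is empty.
\item[(b)] If $\beta_p(\eps)\ne0$, then $\Gamma_p$ is a Jordan curve around $i\sigma_p$. It is symmetric about the imaginary axis, meets that axis in two points, and satisfies
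\begin{equation}\label{e:ellipse}
(\im\lambda-\sigma_p)^2+p^2(\re\lambda)^2=\frac{p^2\beta_p^2}{p^2-1}\big(1+O(\eps^2)\big).
\end{equation}
\end{enumerate}
Here $\sigma_p=(\kappa^2p^2-1)/4+O(\eps^2)$ and $\beta_p=O(\eps^2/p)$. Neither $\eps_0$ nor the error bounds depend on $p$.
\end{theorem}

\begin{proof}
\emph{Localization.} Let $i\sigma$ be an eigenvalue with $\im\sigma\ne0$ and $\re\sigma\ge7/4$. Choose $p$ and the Floquet exponent $\mu$ so that $(\re\sigma,\mu)\in\cW_p$. By Lemma~\ref{l:apriori} the Krein matrix is defined at $(\sigma,\mu)$, and $K\mathbf v=0$ for some $\mathbf v=(v_+,v_-)\ne0$. Since $K(\re\sigma)$ is Hermitian, the imaginary part of $\mathbf v^*K(\sigma)\mathbf v=0$ gives
\[
\re\int_0^1\mathbf v^*\,\partial_\sigma K(\re\sigma+it\im\sigma)\,\mathbf v\,dt=0 .
\]
By \eqref{e:K},
\[
\partial_\sigma K=\operatorname{diag}\big(-p-1-2\xi,\ p-1-2\xi\big)+O(p\delta).
\]
As $|\re\xi|\le1/2$ and $p\ge3$, the real parts of the two diagonal entries have opposite signs and are comparable to $p$. Thus $|v_+|$ and $|v_-|$ are comparable, and $K\mathbf v=0$ implies
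\begin{equation}\label{e:loc}
|K_{++}|+|K_{--}|\le C|K_{+-}| .
\end{equation}
In particular $\xi,\zeta=O(\delta/p)$.

Let $\xi',\zeta'$ be the increments of $\xi,\zeta$ from the point $(\sigma_p,\mu_p)$. In the region $\xi,\zeta=O(\delta/p)$,
\begin{equation}\label{e:linear}
K=\begin{pmatrix}\kappa^2p\xi'-\zeta'&\beta_p\\ \beta_p&-\kappa^2p\xi'-\zeta'\end{pmatrix}+E',
\end{equation}
where $E'$ vanishes at that point and has Lipschitz constant $O(\delta/p)$. Inserting this in \eqref{e:loc} gives $|\xi'|+|\zeta'|\le C|\beta_p|$. If $\beta_p=0$ this forces $\sigma=\sigma_p\in\mathbb R$, a contradiction. This proves (a).

\emph{The curve.} Suppose $\beta_p\ne0$, and write
\[
\sigma=\sigma_p+|\beta_p|\chi,\qquad \mu=\mu_p+|\beta_p|m/\nu,\qquad \alpha=\kappa^2p/\nu=p(1+O(\delta)).
\]
We have shown that unstable eigenvalues satisfy $|\chi|,|m|\le C_1$, for a constant $C_1\ge2$. On the larger set $|\chi|\le4C_1$, $|m|\le C_1$, equation \eqref{e:linear} gives
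\[
\beta_p^{-2}\det K=F_0+F_1,\qquad F_0=\chi^2-1-\alpha^2(m-\chi)^2 .
\]
The function $F_1$ is holomorphic in $\chi$ and real for real arguments. Both $F_1$ and its Lipschitz constant in $m$ are $O(\delta)$. The zeros of $F_0$ are $X_0\pm\sqrt{\Delta_0}$, where
\[
X_0=\frac{\alpha^2m}{\alpha^2-1},\qquad \Delta_0=\frac{\alpha^2m^2-\alpha^2+1}{(\alpha^2-1)^2}.
\]
They lie inside the circle $|\chi|=4C_1$, and $|F_0|\ge\alpha^2$ on that circle. By Rouch\'e's theorem $\det K$ also has two zeros inside. Write them as $X\pm\sqrt\Delta$, with $X(m)$ and $\Delta(m)$ real.

For $k=1,2$ the sums of the $k$-th powers of the two pairs of zeros differ by
\[
-\frac{k}{2\pi i}\oint\chi^{k-1}\log(1+F_1/F_0)\,d\chi .
\]
Therefore $X-X_0$ and $\Delta-\Delta_0$ are $O(\delta/\alpha^2)$ in the Lipschitz norm. The function $\alpha^2\Delta_0$ is a parabola whose two zeros are simple, uniformly in $p$. It follows that $\Delta<0$ on exactly one interval, on which $X$ is strictly increasing and changes sign. Over the closure of this interval the points $X\pm i\sqrt{-\Delta}$ trace a Jordan curve around the origin. Finally,
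\[
X^2-\alpha^2\Delta=\frac{\alpha^2}{\alpha^2-1}+O(\delta),
\]
which is \eqref{e:ellipse}.
\end{proof}

\begin{remark}
The spectrum is symmetric about the real axis. In the strip $|\im\lambda|\le7/4$ the only multiple eigenvalues at $\eps=0$ are $0$ and $\pm3i/4$, and simple eigenvalues stay on the imaginary axis. By Lemma~\ref{l:apriori} and compactness, the unstable spectrum in this strip is the figure eight of \cite{BMV1} together with the two isolas of \cite{BMV4}. Thus all of the unstable spectrum of a small wave is accounted for.
\end{remark}

\section{First application: existence and size of each isola}\label{s:5}

We now prove the deep-water conjecture of \cite{BCMV}. In this section $p$ is fixed, and constants may depend on it.

\begin{theorem}\label{t:size}
For every $p\ge3$,
\[
\beta_p(\eps)=\frac{p^2-1}{4\,p!}\,\eps^{p+2}+O(\eps^{p+4})\qquad\text{as }\eps\to0 .
\]
Consequently the $p$-th isola exists for all sufficiently small $\eps>0$, and
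\[
\max_{\lambda\in\Gamma_p}\re\lambda=\frac{\sqrt{p^2-1}}{4\,p!}\,\eps^{p+2}+O(\eps^{p+4}).
\]
\end{theorem}

\begin{proof}
By \eqref{e:born} with $\rho=1$, and by Lemma~\ref{l:Q},
\[
K^0_{+-}=\eps^pQ_p(\delta)+O(\delta^2\eps^p)=\frac{p^2-1}{4\,p!}\,\eps^{p+2}+O(\eps^{p+4}).
\]
It remains to show that $K_{+-}-K^0_{+-}=O(\eps^{p+4})$ at $(\sigma_p,\mu_p)$. By Lemma~\ref{l:compare} this holds whenever $J\ge2$. Since $\mu_p=(p+1)^2/4+O(\delta)$, the only other case is $p=n=3$. In that case $J=1$ and $|n+1-\mu_p|=O(\delta)$, so the lemma gives the bound $O(\eps^7)$. The growth rate follows from \eqref{e:ellipse}.
\end{proof}

\begin{remark}
The case $p=2$ is different, because the wavenumber $-3/4$ then contributes at leading order. It provides a check, which is not used in the proofs. The Hill term is $3\eps^4/8$. To leading order, the modes with wavenumbers $9/4$ and $1/4$ have components $-27\eps^3/128$ and $-\eps/4$ at the wavenumber $-3/4$. There $r=3/2$ and $d=3$, so the effective multiplier is $r/(1-r/d)=3$. This gives
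\[
\beta_2\approx\Big(\frac38-\frac{81}{512}\Big)\eps^4=\frac{111}{512}\,\eps^4 .
\]
The growth rate $\beta_2/\sqrt3\approx37\sqrt3\,\eps^4/512$ is the one proved in \cite{BMV4}.
\end{remark}

\section{Application: amplitudes at which an isola is absent}\label{s:6}

\subsection{The first closing}

The relative correction in Theorem~\ref{t:size} grows exponentially with $p$, and it has the opposite sign to the leading term.

\begin{theorem}\label{t:close}
As $p\to\infty$, uniformly for $0<\eps^2\le2^{1-p}$,
\begin{equation}\label{e:uniform}
\beta_p(\eps)=\frac{p^2-1}{4\,p!}\,\eps^{p+2}\Big(1-2^p\eps^2+O(p^{-1/2})\Big).
\end{equation}
Hence for all large $p$ there is an amplitude
\[
\eps_p=2^{-p/2}\big(1+O(p^{-1/2})\big)
\]
such that the $p$-th isola is present for $0<\eps<\eps_p$ and absent for $\eps=\eps_p$. It is present again for $\eps^2=2^{1-p}$.
\end{theorem}

\begin{proof}
Take $\rho=p/3$. Since $e^{1/3}<2$, the quantity $\rho^3\delta e^\rho$ tends to zero, so \eqref{e:Qbound} and \eqref{e:born} apply. Let
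\[
q^{(1)}=\delta\sum_{j\ne0}\eps^{|j|}Q^{(1)}_{|j|}e^{ijs}.
\]
By \eqref{e:Qbound}, $\|q-q^{(1)}\|_\rho\le C\rho^3(\delta e^\rho)^2$. In \eqref{e:born} replace $\hat q_p$ by $\eps^p(\delta Q_p^{(1)}+\delta^2Q_p^{(2)})$, and replace $q$ by $q^{(1)}$ in the sum. By Stirling's formula the total error, including the remainder in \eqref{e:born}, is at most
\[
C(\rho^3\delta e^\rho)^3(\eps/\rho)^p\le Cp^{10}\,\frac{3^p}{p!}\,\delta^3\eps^p\le Cp^{10}\Big(\frac34\Big)^p\,\frac{\eps^{p+2}}{p!}.
\]

The terms of the sum with $j<0$ or $j>p$ contribute $O(\delta^3\eps^pQ_p^{(1)})$. For $0<j<p$ we have $d_{-j}=-j(p-j)(1+O(\delta))$ at the point $(\sigma_p,\mu_p)$. These terms therefore contribute $\delta^2\eps^p(1+O(\delta))$ times
\begin{align*}
\sum_{j=1}^{p-1}\frac{Q_j^{(1)}Q_{p-j}^{(1)}}{j(p-j)}
&=\frac1{16\,(p-2)!}\sum_{j=1}^{p-1}\binom{p-2}{j-1}\Big(1-\frac1{j^2}\Big)\Big(1-\frac1{(p-j)^2}\Big)\\
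&=\frac1{64}\,\frac{p^22^p}{p!}\big(1+O(p^{-1})\big).
\end{align*}
Adding $Q_p^{(2)}$ gives $-2^pQ_p^{(1)}(1+O(p^{-1/2}))$. Thus $K^0_{+-}$ has the form \eqref{e:uniform}. By Lemma~\ref{l:compare}, $K_{+-}$ differs from it by at most $(C\eps)^{p+p^2/25}$, which is absorbed in the error term.

By \eqref{e:uniform} the continuous function $\beta_p$ is positive for small $\eps$ and negative at $\eps^2=2^{1-p}$. Let $\eps_p$ be its first positive zero, and apply Theorem~\ref{t:structure}.
\end{proof}

\subsection{All isolas at once}

Theorem~\ref{t:close} gives arbitrarily small Stokes waves with a missing isola. We now show that such waves are exceptional.

\begin{theorem}\label{t:all}
If $\eps_0$ is small enough, then for every $p\ge3$ the zeros of $\beta_p$ in $(0,\eps_0)$ are isolated. The set of $\eps\in(0,\eps_0)$ for which some isola is absent is therefore countable, and it accumulates at zero.
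\end{theorem}

\begin{proof}
We first consider Hill's equation alone. At $\xi=0$ the symmetry $j\mapsto-p-j$ gives $K^0_{++}=K^0_{--}$. For $\xi=0$ and $|\zeta|\le1/2$, the series of Section~\ref{s:hill} converges for complex $\eps$ in a disc $|\eps|<\eps_1$ which does not depend on $p$. By \eqref{e:diag} and the contraction principle, the equation $K^0_{++}=0$ has a holomorphic solution $\zeta(\eps)$ in this disc. Let $\beta_p^0(\eps)$ be the value of $K^0_{+-}$ at this solution.

The function $\beta_p^0$ is holomorphic and bounded by one. As in Theorem~\ref{t:size}, the coefficient of $\eps^{p+2}$ in its Taylor series is $Q_p^{(1)}$. Cauchy's estimate gives
\begin{equation}\label{e:lower}
\max_{|\eps|\le\eps_1/2}|\beta_p^0|\ge e^{-Cp\log p}.
\end{equation}

Fix a small $\eps_0\le\eps_1/2$, and let $\eps'\in(0,\eps_0)$. Consider any $n$ with $n\le\mu_p(\eps')\le n+1$; there are at most two. The value of $\mu$ at $\xi=\zeta=0$ has $\eps$-derivative $O(p^2)$. So the $n$-th branch of \eqref{e:cross} can be solved on an open interval $I\subset(0,\eps_0)$ which contains $\eps'$ and has length at least $cp^{-2}$. By the implicit function theorem, the resulting off-diagonal entry $\beta_{p,n}$ is real analytic on $I$. At each point near $\eps'$, $\beta_p$ equals one of the functions $\beta_{p,n}$. It therefore suffices to show that $\beta_{p,n}$ does not vanish identically.

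By Lemma~\ref{l:compare}, the contractions \eqref{e:cross} for $K$ and $K^0$ differ by at most $(C\eps)^{2J}$. The same is then true of their fixed points, and so
\[
|\beta_{p,n}-\beta_p^0|\le(C\eps_0)^{p^2/25}\le e^{-p^2}\qquad\text{on }I.
\]
Suppose that $\beta_{p,n}\equiv0$, so that $|\beta_p^0|\le e^{-p^2}$ on $I$. Let $H$ be the Green potential, in the disc $|\eps|<\eps_1$, of normalized length measure on $I$. Then $H\le C\log p$ everywhere, and $H\ge c$ for $|\eps|\le\eps_1/2$. The maximum principle on the complement of $\overline I$ gives
\[
\log|\beta_p^0|\le-\frac{p^2H}{C\log p}.
\]
This contradicts \eqref{e:lower} once $p$ exceeds some $p_0$.

For the finitely many $p\le p_0$, Theorem~\ref{t:size} shows that $\beta_p$ has no zeros once $\eps_0$ is decreased. The accumulation at zero follows from Theorem~\ref{t:close}.
\end{proof}

\subsection{Proof of Lemma~\ref{l:Q}}\label{s:proof}

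Let $\vartheta=i\partial_s$. At fixed $\delta=zz^*$ this is $z\,d/dz$. Since $i\partial_\tau=\kappa\sqrt\Omega\,\vartheta$, the equations \eqref{e:basic} form a closed system for $(\omega,b)$:
\begin{equation}\label{e:ode}
\vartheta\omega=-\frac{b\,\omega}{\kappa\sqrt\Omega},\qquad
\vartheta b=\frac{g\,(bP-1/P)}{\kappa\sqrt\Omega}.
\end{equation}
Here, by \eqref{e:stokes} and \eqref{e:basic},
\begin{equation}\label{e:Om}
\Omega=g+\omega(g-b)+O\big((1+|b|)|\omega|^2\big).
\end{equation}
We use this system to continue $\Omega$ to large $|z|$. Write $\mathcal E=|\delta|e^{|z|}$.

\begin{lemma}\label{l:ell}
The function $\ell=\log\Omega$ extends holomorphically in $(z,\delta)$ to the region $|z|\ge\rho_0$, $\mathcal E\le c$, and there
\[
\ell=\delta(e^z-1)-\delta^2e^{2z}+O\big(\mathcal E^2/|z|+\mathcal E^3\big).
\]
\end{lemma}

\begin{proof}
First set $z^*=0$. Then $\delta=0$, $\omega=z^*e^{i(u-s)}=0$, and $P=\Omega=g=\kappa=1$. The second equation in \eqref{e:ode} becomes $zb_z=b-1$. Since $b=1-2\eps\cos u+O(\eps^2)$, its solution is $b=1-z$. The first equation becomes $z\partial_z\log(\omega/z^*)=1-b=z$, so that $\omega/z^*=e^z$.

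This suggests the new unknowns $A,B$ defined by
\[
\omega=\frac{\delta}{z}\,e^{z+A},\qquad b=1-z(1+B).
\]
On the circle $|z|=\rho_0$ we have $z^*=O(\delta)$, and so $A,B=O(\delta)$. We integrate \eqref{e:ode} outward along rays.

As long as $|A|,|B|\le1$ and $\mathcal E$ is small, we have $\omega=O(\mathcal E/|z|)$ and $b=O(|z|)$. Then $\Omega=1+O(\mathcal E)$ by \eqref{e:Om}, and the system reads
\begin{equation}\label{e:AB}
\vartheta B=O(\mathcal E),\qquad \vartheta A=zB+b\Big(1-\frac1{\kappa\sqrt\Omega}\Big).
\end{equation}
Integration gives first $B=O(\mathcal E/|z|)$, and then $A=O(\mathcal E)$. If $c$ is small, the bounds $|A|,|B|\le1$ are therefore never reached, and the solution exists throughout the stated region. It is holomorphic in $(z,\delta)$, by holomorphic dependence on initial data and parameters.

Substituting these bounds in \eqref{e:Om} gives
\begin{equation}\label{e:Om2}
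\Omega=1-\delta+\delta e^z(1+A)+O\big(\mathcal E^2/|z|+\mathcal E^3\big).
\end{equation}
In particular $1-1/(\kappa\sqrt\Omega)=\frac12\delta e^z+O(|\delta|+\mathcal E^2)$. The second equation in \eqref{e:AB} now becomes
\[
\vartheta A=-\tfrac12\delta ze^z+O\big(\mathcal E+|z|\mathcal E^2\big),
\]
so that $A=-\frac12\delta e^z+O(\mathcal E/|z|+\mathcal E^2)$. Insert this in \eqref{e:Om2} and take the logarithm.
\end{proof}

In terms of $\ell$, the potential \eqref{e:Q} is
\[
Q=-\tfrac14e^\ell+\kappa^2\big(\tfrac14\vartheta^2\ell-\tfrac1{16}(\vartheta\ell)^2\big),
\]
and $Q_j(\delta)$ is the coefficient of $z^j$ in its Laurent series. Let $\rho\ge1$ and $|\delta|\le2ce^{-\rho}$, with $c$ now smaller. By Lemma~\ref{l:ell}, $\ell$ is bounded for $\rho\le|z|\le\rho+2$. Hence $|Q|\le C\rho^2$ on the circle $|z|=\rho+1$. Cauchy's estimates, first in $z$ and then in $\delta$, give \eqref{e:Qbound}.

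It remains to find the coefficients. Write $\ell=\delta\ell_1+\delta^2\ell_2+\cdots$. By Lemma~\ref{l:ell},
\[
\ell_1=e^z-1,\qquad \ell_2=-e^{2z}+O\big(e^{2|z|}/|z|\big).
\]
The zeroth-order term of $Q$ is $-1/4$. The first-order term is $\frac14(\vartheta^2-1)\ell_1$, which gives $Q_j^{(1)}$. The second-order term is
\[
\tfrac14(\vartheta^2-1)\ell_2-\tfrac1{16}z^2e^{2z}-\tfrac18\ell_1^2+\tfrac12\kappa'(0)\,\vartheta^2\ell_1 .
\]
Cauchy's estimate on the circle $|z|=j/2$, together with Stirling's formula, shows that the coefficient of $z^j$ in $\ell_2$ is $-(2^j/j!)(1+O(j^{-1/2}))$. The coefficient of $z^j$ in $z^2e^{2z}$ is $j(j-1)2^j/(4\,j!)$. The last two terms contribute $O(2^j/j!)$. Therefore
\[
Q_j^{(2)}=-\Big(\frac14+\frac1{64}\Big)\frac{j^22^j}{j!}\big(1+O(j^{-1/2})\big),
\]
which completes the proof of Lemma~\ref{l:Q}. \qed

\end{document}
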